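\documentclass[a4paper]{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}

\title{Even cusp forms for the Hecke triangles of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we describe the even Maa{\ss} cusp forms of bounded eigenvalue on the hyperbolic triangle with angles $(\pi/2,\pi/q,0)$ for all large real $q$. They occur exactly along finitely many asymptotically geometric sequences of parameters. One such sequence is $q_n\sim C\,2^n$, with $C$ given by a value of the Riemann zeta function. The countable exceptional set in the theorem of Hillairet and Judge is therefore infinite. We also show that almost no terms of these sequences are integers: for every $\Lambda$ there is a $\delta>0$ such that only $O((\log Q)^{1-\delta})$ of the Hecke triangle groups $G_q$ with $q\le Q$ have an even cusp form with eigenvalue at most $\Lambda$. No hypothesis on multiplicities is made.
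\end{abstract}

\maketitle

\section{Introduction}

This paper takes up a problem raised at the end of \cite{MMS}. There Mayer, M\"uhlenbruch and Str\"omberg wrote the Selberg zeta function of the Hecke triangle group $G_q$ as a quotient of Fredholm determinants of transfer operators,
\[
Z_S(s)=\frac{\det(1-\mathcal L_s)}{\det(1-\mathcal K_s)},
\]
and they suggested that the singular limit $q\to\infty$ should tell us something about the Phillips--Sarnak conjecture \cite{PS85}. The zeros of $Z_S$ at points $s=\frac12+it$ with $t>0$ come from Maa{\ss} cusp forms. Odd cusp forms exist in abundance for every $q$. Even ones exist for the arithmetic groups $G_3,G_4,G_6$ and are expected not to exist for any other Hecke triangle group \cite{PS92}, in agreement with Hejhal's computations \cite{He92}. M\"oller and Pohl \cite{MP} have characterized both kinds by eigenfunctions of transfer operators, but this does not decide their existence.

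The even forms are Neumann eigenfunctions on a triangle with angles $(\pi/2,\pi/q,0)$, and this triangle exists for every real $q>2$. Phillips and Sarnak proposed the whole family as a model problem. Judge \cite{Ju}, using a degeneration related to that of Wolpert \cite{Wo}, showed that only countably many $q$ carry even cusp forms, under an unproved hypothesis on the multiplicities at $q=\infty$. Hillairet and Judge \cite{HJ} removed the hypothesis by letting $q$ tend to $2$ instead. As they point out, countability gives no information about the integers $q$. In the other direction, the only parameters known to us to be exceptional were $3$, $4$ and $6$.

We determine the shape of the exceptional set near $q=\infty$ in every bounded range of eigenvalues. It is a finite union of sequences
\begin{equation}\label{seq}
q_n\sim C e^{\pi n/\tau},
\end{equation}
along which the eigenvalue tends to $\frac14+\tau^2$. Here $\tau$ is either the spectral parameter of an even cusp form for the theta group or a multiple of $\pi/\log2$. Such sequences really occur. Every simple even cuspidal eigenvalue with $\tau\notin\frac{\pi}{\log 2}\IZ$ produces exactly one. For $\tau=\pi/\log 2$ an Eisenstein series produces the sequence
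\begin{equation}\label{explicit}
q_n=C\,2^n+O(n2^{-n}),\qquad
C=\pi^2\exp\Big(-\frac{\arg\big(\Gamma(i\tau)\,\zeta(1+2i\tau)\big)}{\tau}\Big).
\end{equation}
Hence infinitely many non-arithmetic Hecke triangles have an embedded Neumann eigenvalue, and the conjecture becomes false if $q$ is allowed to be real. For the groups $G_q$ it includes the Diophantine assertion that the numbers \eqref{seq} are not integers. For $\Lambda\ge21$ the number of real exceptional $q\le Q$ has order $\log Q$. For the integers we prove
\begin{equation}\label{count}
\#\{q\le Q: G_q\text{ has an even cusp form with eigenvalue}\le\Lambda\}=O\big((\log Q)^{1-\delta}\big),
\end{equation}
with $\delta>0$ depending on $\Lambda$. This falls short of the conjecture. We do not show that the set in \eqref{count} stays bounded, and we say nothing about large eigenvalues of a single group.

The main analytic fact is that the eigenvalue problem continues in $\theta=\pi/q$ to a sector of opening greater than $\pi$, where it is even in $\theta$ up to exponentially small terms. The theorems of Ramis--Sibuya and Watson then show that a quantity which vanishes to all orders at $q=\infty$ vanishes identically. In this way the theorem of \cite{HJ} can take the place of the multiplicity hypothesis.

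Several of the ideas have precedents. Selberg \cite{Se} studied the poles of the Eisenstein series in the limit $q\to\infty$. Eigenfunctions with a logarithmic singularity at a vertex go back to Hejhal \cite{He81} and Colin de Verdi\`ere \cite{CdV}. Bound states created by tuning a phase are familiar in physics \cite{FW}. The closest analogue of \eqref{seq} is due to Bruggeman, Fraczek and Mayer \cite{BFM}. For Selberg's family of characters of $\Gamma_0(4)$ they found curves of resonances which touch the critical line at nearly geometric sequences of parameters, and the numbers $\pi k/\log 2$ play a role there too. The determinants used for \eqref{count} are modelled on those of Pisot \cite{Pi}.

The paper is arranged as follows. In Section~\ref{back} we fix coordinates on the Hecke triangles and collect facts on the theta group and on asymptotic series. In Section~\ref{pseudo} we construct a Fredholm operator whose kernel consists of the pseudo cusp forms. Section~\ref{real} decides when a pseudo cusp form is a true one, which gives \eqref{seq} and \eqref{explicit} in Theorems~\ref{structure} and~\ref{eisenstein}. In Section~\ref{integer} we return to the groups $G_q$ and obtain \eqref{count} as Theorem~\ref{main}.

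\section{Background}\label{back}

\subsection{The Hecke triangles}

For $0\le\theta<\pi/2$ put
\[
\cT_\theta=\{z=x+iy\in\IH:\ 0\le x\le\cos\theta,\ |z|\ge1\},\qquad q=\pi/\theta .
\]
The vertices $i$, $e^{i\theta}$, $\infty$ have the angles $\pi/2$, $\theta$, $0$. Let $\Delta=-y^2(\partial_x^2+\partial_y^2)$. We write eigenvalues as $\mu=s(1-s)=\frac14+t^2$, where $s=\frac12+it$.

For $\theta>0$ an \emph{even cusp form} on $\cT_\theta$ is a Neumann eigenfunction of finite energy which has mean zero on the horizontal segments with $y>1$. If $q$ is an integer, the reflections in the sides generate the extension of $G_q$ by $z\mapsto-\bar z$, so these are just the even Maa{\ss} cusp forms of $G_q$. We will use the following result.

\begin{theorem}[Hillairet and Judge {\cite[Theorem 1.1]{HJ}}]\label{HJ}
For all but countably many $\theta\in(0,\pi/2)$ the Neumann Laplacian on $\cT_\theta$ has no nonconstant square-integrable eigenfunction.
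\end{theorem}

The triangle has two \emph{ends}: one at $\infty$, and one at $e^{i\theta}$, which we label by $*$. In each of them we use coordinates $0\le\xi\le1$, $\eta\ge Y$, with $Y$ large. At $\infty$ they are given by $z=(\xi+i\eta)\cos\theta$. At $*$ take geodesic polar coordinates $(r,\alpha)$, with $\alpha$ measured from the circular side, and put $\alpha=\theta\xi$ and $\cosh r=\coth\theta\eta$. The metric becomes
\[
V_\theta(\eta)\,(d\xi^2+d\eta^2),\qquad V_\theta(\eta)=\frac{\theta^2}{\sinh^2\theta\eta}.
\]
At $\infty$ it has the same form with $V_0(\eta)=\eta^{-2}$. Explicitly, the point with coordinates $(\xi,\eta)$ at $*$ is
\begin{equation}\label{Psi}
\Psi_\theta(\xi,\eta)=\exp\left(\frac{\xi\theta}{2\sin\theta}
\begin{pmatrix}\cos\theta&-1\\1&-\cos\theta\end{pmatrix}\right)e^{i\psi},
\qquad \tan\frac\psi2=\frac{\tan(\theta/2)}{\tanh(\theta\eta/2)} .
\end{equation}
This is analytic in $\theta^2$, also at $\theta=0$, where it reduces to $(1+z)/(1-z)=-\xi+i\eta$.

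\subsection{The theta group}

The triangle $\cT_0$ is half of a fundamental domain for the theta group, which $z\mapsto(z+1)/2$ conjugates to $\Gamma_0(2)$. Its even cusp forms are the Neumann eigenfunctions with mean zero in $\xi$ in both ends. Let $m(t)$ be the dimension of the space of those with eigenvalue $\frac14+t^2$.

\begin{lemma}\label{21}
The theta group has no even cusp form with eigenvalue $\mu\le21$.
\end{lemma}

This is well known numerically. We include a proof.

\begin{proof}
Otherwise the theory of newforms (see e.g.\ \cite{St}) gives an even Hecke newform $f$ of level $N\in\{1,2\}$ with such an eigenvalue. It satisfies
\[
f(iy)=\sum_{n\ge1}a_nn^{-1/2}g(ny)=\pm f\big(i/(Ny)\big),\qquad g(y)=\sqrt y\,K_{s-1/2}(2\pi y).
\]
Here $a_1=1$ and $\sqrt n\,|a_n|\le\sum_{d\mid n}d\le n^2$, and $\sqrt2\,|a_2|=1$ if $N=2$. With $y_0=N^{-1/2}$, either $f(iy)$ or its derivative vanishes at $y_0$.

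We have $g''=Wg$, where $W=4\pi^2-\mu y^{-2}$ is increasing. By comparison with exponentials, $h=-g'/g$ satisfies $\sqrt W\le h\le2\pi$ wherever $W\ge0$. So $h\ge3.2$ for $y\ge0.85$ and $h\ge4.2$ for $y\ge1$. On $[2^{-1/2},0.85]$ we have $h'=h^2-W<13$ as long as $0\le h\le 3.2$. Hence $g>0$ and $h\ge1$ there.

It follows that $g(2y_0)/g(y_0)$ is at most $0.095$ for $N=2$ and at most $0.016$ for $N=1$. Moreover $g((n+1)y_0)/g(ny_0)\le0.052$ for $n\ge2$. In both cases
\[
\sum_{n\ge2}\sqrt n\,|a_n|\,\frac{g(ny_0)}{g(y_0)}\le0.095\Big(1+\sum_{n\ge3}n^2\,0.052^{\,n-2}\Big)<0.15<\frac1{2\pi}.
\]
Thus at $y_0$ the first term dominates both in $f(iy)$ and in its derivative, a contradiction.
\end{proof}

Let $\zeta^*(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$. Let $E(z)$ be the completed Eisenstein series of the modular group, with constant term
\[
c(y)=\zeta^*(2s)\,y^s+\zeta^*(2-2s)\,y^{1-s}.
\]
It is holomorphic in $\mu\ne0$. Put $\tilde c(y)=c(y/2)$. The functions
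\[
F_1(z)=E(z),\qquad F_2(z)=E\big((z+1)/2\big)
\]
satisfy the Neumann condition on $\cT_0$. In terms of $z'=(1+z)/(1-z)$ they are $E((z'+1)/2)$ and $E(z')$. Hence their constant terms in the ends $(\infty,*)$ are $(c,\tilde c)$ and $(\tilde c,c)$, respectively. Writing $[f,g]=fg'-f'g$, we have
\begin{equation}\label{wronski}
[c,\tilde c]=(1-2s)\,(2^{s-1}-2^{-s})\,\zeta^*(2s)\,\zeta^*(2-2s).
\end{equation}
The zeta function has no zeros on $(0,2)$ or on the line $\re s=1$, and at $s=\frac12$ the zeros and poles in \eqref{wronski} cancel. So for $\mu>0$ this Wronskian vanishes precisely at
\[
t=\tau_k:=\frac{\pi k}{\log2},\qquad k=1,2,\dots,
\]
and these zeros are simple. At $t=\tau_k$ we have $\tilde c=\omega c$ with $\omega=(-1)^k/\sqrt2$. We put
\[
\Sigma=\{t>0: m(t)>0\}\cup\{\tau_1,\tau_2,\dots\}.
\]

\subsection{Asymptotic series on wide sectors}

Call a function $f(\theta)$ with values in a Banach space \emph{admissible} if it is bounded and holomorphic on a sector $S=\{0<|\theta|<r,\ |\arg\theta|<\alpha\}$ with $\pi/2<\alpha<\pi$, and if for some $c_0>0$
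\[
f(\theta)-f(-\theta)=O(e^{-c_0/|\theta|})\qquad\text{whenever }\pm\theta\in S .
\]
We identify functions which agree for small $\theta>0$. Two classical theorems apply to such functions (see \cite{Ba}).

By the theorem of Ramis and Sibuya, bounded holomorphic functions on sectors covering a punctured disc, with differences $O(e^{-c_0/|\theta|})$ on the overlaps, have a common asymptotic series of Gevrey order one. Applied to $f(\theta)$ and $f(-\theta)$, this gives an asymptotic series $\hat f$ in powers of $\theta^2$. We write $f(0)$ for its constant term. By Watson's theorem, a function on a sector of opening greater than $\pi$ is determined by its asymptotic series of Gevrey order one. So
\begin{equation}\label{watson}
\hat f=0\quad\text{implies}\quad f=0 .
\end{equation}

A holomorphic map defined near $f(0)$ is locally Lipschitz, so it takes $f$ to an admissible function. In particular the scalar admissible functions form a ring $\cA$. By \eqref{watson}, $\cA$ embeds in $\IC[[\theta]]$, and its field of fractions $\cF$ embeds in $\IC((\theta))$. A \emph{Puiseux expansion} will mean an asymptotic series in nonnegative powers of some $\theta^{1/p}$, valid in a sector around the positive axis.

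\begin{lemma}\label{roots}
Let $P\in\cA[\mu]$ be monic, with real coefficients for $\theta>0$ and with $P(0,\mu)=(\mu-\mu_0)^e$. On a small sector around the positive axis the distinct roots of $P$ are holomorphic functions $\mu_j(\theta)$ with distinct Puiseux expansions. Moreover:
\begin{enumerate}
\item Each $\mu_j$ is real either for all small $\theta>0$ or for none.
\item Let $g(\theta,\mu)$ be admissible, with values in the bounded holomorphic functions on a disc around $\mu_0$. Then $g(\theta,\mu_j(\theta))$ either vanishes identically or has a nonzero Puiseux expansion. In the second case it has no zeros for small $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_1\in\cF[\mu]$ be a monic irreducible factor of $P$, of degree $l$. Its discriminant is a nonzero element of $\cF$, so it has no zeros for small $\theta$. Hence the roots of $P_1$ are $l$ distinct holomorphic functions.

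By Puiseux's theorem $\hat P_1$ has $l$ distinct formal roots. Substituting a long truncation of one of them into $P_1$ gives $O(\theta^N)$, with $N$ as large as we please. So some root of $P_1$ lies within $O(|\theta|^{N/l})$ of the truncation. Different truncations are separated by a fixed power of $|\theta|$. This matches the roots bijectively with the formal roots, which are therefore their expansions. Different irreducible factors have no common formal root.

If the expansion of $\mu_j$ has a non-real coefficient, then $\mu_j$ is not real for small $\theta>0$. Otherwise $\overline{\mu_j(\bar\theta)}$ is a root with the same expansion, and so equals $\mu_j$. This proves (1).

For (2), integration over a small circle around $\mu_0$ defines a polynomial
\[
R(\theta,\mu)=\frac1{2\pi i}\oint\frac{g(\theta,z)}{P(\theta,z)}\,\frac{P(\theta,z)-P(\theta,\mu)}{z-\mu}\,dz\ \in\cA[\mu],
\]
which agrees with $g$ at the roots of $P$. Thus $g(\theta,\mu_j)$ has the expansion $\hat R(\hat\mu_j)$. If this is zero, the irreducible factor belonging to $\mu_j$ divides $R$ in $\cF[\mu]$, and then $R(\theta,\mu_j)=0$ identically.
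\end{proof}

\section{Pseudo cusp forms for the Hecke triangles}\label{pseudo}

Fix $\Lambda>0$ and $\theta_0\in[0,\pi/2)$, and let $|\mu|<\Lambda+1$. We choose $Y$ large in terms of $\Lambda$ and $\theta_0$. For $\theta$ near $\theta_0$ let $\Omega_\theta$ be the compact part of $\cT_\theta$ which remains when both ends are cut off at $\eta=Y$.

\subsection{The compact part and the ends}

\begin{lemma}\label{diffeo}
There are diffeomorphisms $\Omega_{\theta_0}\to\Omega_\theta$ which preserve $\xi$ on both cuts, such that the coefficients of the pulled back metric extend holomorphically in $\theta^2$ to a neighbourhood of $\theta_0^2$, with values in $C(\Omega_{\theta_0})$.
\end{lemma}

\begin{proof}
Attach to the vertices $e^{i\theta_0},\infty,i$ the maps
\[
\phi_1=\Psi_\theta\circ\Psi_{\theta_0}^{-1},\qquad \phi_2(z)=z\cos\theta/\cos\theta_0,\qquad \phi_3(z)=z .
\]
They are defined near $\Omega_{\theta_0}$, analytic in $\theta^2$ by \eqref{Psi}, and equal to the identity at $\theta_0$. Each takes the two boundary geodesics through its vertex to the corresponding geodesics for $\cT_\theta$.

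Choose a smooth partition of unity $(\chi_j)$ on $\Omega_{\theta_0}$ such that $\chi_j$ vanishes near the side opposite the $j$-th vertex, and $\chi_1$, $\chi_2$ equal $1$ near their respective cuts. Form $\sum\chi_j\phi_j$ in the Klein model. Geodesics are straight lines there, so this map takes each boundary arc of $\Omega_{\theta_0}$ to the corresponding arc of $\Omega_\theta$. It is $C^1$-close to the identity and hence is the required diffeomorphism.
\end{proof}

In the ends we expand in $e_0=1$ and $e_n=\sqrt2\cos\pi n\xi$. The $n$-th mode of a solution of $\Delta u=\mu u$ satisfies
\begin{equation}\label{mode}
-f''+\pi^2n^2f=\mu V_\theta f,
\end{equation}
with $\theta$ replaced by $0$ in the end at $\infty$. For $n\ge1$ let $f_n$ be the solution asymptotic to $e^{-\pi n\eta}$, and put $N_n(\theta,\mu)=-f_n'(Y)/f_n(Y)$.

\begin{lemma}\label{DtN}
Regard $(N_n(\theta,\mu)-\pi n)_{n\ge1}$ as a function of $\theta$ with values in the bounded holomorphic maps from $\{|\mu|<\Lambda+1\}$ to $\ell^\infty$. It is holomorphic near every $\theta>0$. It also extends to an admissible function, whose constant term is its value at $\theta=0$.
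\end{lemma}

\begin{proof}
Put $k=\pi n$ and $f_n=e^{-k\eta}h$. Then
\begin{equation}\label{volterra}
h(\eta)=1-\mu\int_\eta^\infty\frac{1-e^{-2k(v-\eta)}}{2k}\,V_\theta(v)h(v)\,dv .
\end{equation}
Suppose we integrate along a path from $Y$ to infinity on which $\re v$ increases and $\int|V_\theta|\,|dv|=O(1/Y)$. Then iteration solves \eqref{volterra}. It gives $h=1+O(1/Y)$ and $h'=O(1/Y)$ on the path, uniformly in $n$ and $\mu$. For $\theta$ near the positive axis the real half-line is such a path. This proves the first assertion, and also continuity of each $N_n$ as $\theta\downarrow0$.

Now let $|\theta|<1/Y$ and $\psi=\arg\theta\in(-2\pi/3,2\pi/3)$. Follow the real axis from $Y$ to $1/|\theta|$, and then the ray $v=(1+re^{-i\psi/2})/|\theta|$, $r\ge0$. On the ray $\theta v=e^{i\psi}+re^{i\psi/2}$. So $|\theta v|\le3<\pi$ for $r\le2$, and $\re\theta v\ge(r-1)/2$ for $r\ge2$. Thus $V_\theta(v)=O(|v|^{-2})$ uniformly on the whole path, which is therefore of the required kind. By Cauchy's theorem a small change of the path does not change $h$. We may thus keep the path fixed when $\theta$ varies slightly, and $N_n$ is holomorphic in $\theta$.

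Suppose both $\theta$ and $-\theta$ lie in this sector. Since $V_\theta=V_{-\theta}$, the two functions $f_n$ solve the same equation on $[Y,1/|\theta|]$. Their Wronskian is constant, and at the right endpoint it is $O(e^{-2k/|\theta|})$. Dividing by their values at $Y$ we get
\[
N_n(\theta,\mu)-N_n(-\theta,\mu)=O\big(e^{-2\pi n(1/|\theta|-Y)}\big).\qedhere
\]
\end{proof}

\subsection{The operator $B(\theta,\mu)$}

By a \emph{solution} on $\cT_\theta$ we mean a Neumann solution of $\Delta u=\mu u$ away from the vertex $e^{i\theta}$ whose modes with $n\ge1$ are multiples of $f_n$ in both ends. No condition is put on its constant terms $u_\infty(\eta)$ and $u_*(\eta)$. Following \cite{He81}, we call a nonzero solution with $u_\infty=0$ a \emph{pseudo cusp form}.

For $\theta>0$ the constant term $u_*$ is either a multiple of the Legendre function $P_{s-1}(\coth\theta\eta)$, or it grows linearly in $\eta$ and has infinite energy. The even cusp forms are exactly the pseudo cusp forms of the first kind.

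Identify $H^1(\Omega_\theta)$ with $H=H^1(\Omega_{\theta_0})$ by Lemma~\ref{diffeo}. For $u\in H$ let $u_{\infty,n}$ and $u_{*,n}$ be the coefficients of its traces on the cuts with respect to $(e_n)$. By the trace theorem, the symmetric bilinear form
\begin{align*}
a(u,v)={}&\int_{\Omega_\theta}(\nabla u\cdot\nabla v-\mu uv)\,dA\\
&+\sum_{n\ge1}\big(N_n(0,\mu)\,u_{\infty,n}v_{\infty,n}+N_n(\theta,\mu)\,u_{*,n}v_{*,n}\big)
\end{align*}
is bounded on $H$. By Green's formula, $u\in H$ extends to a solution with $u_\infty'(Y)=p_\infty$ and $u_*'(Y)=p_*$ if and only if
\[
a(u,v)=p_\infty v_{\infty,0}+p_*v_{*,0}\qquad\text{for all }v\in H .
\]
The symmetry of $a$ shows that two solutions with the same $\theta$ and $\mu$ satisfy
\begin{equation}\label{green}
[u_\infty,v_\infty]+[u_*,v_*]=0 .
\end{equation}
The pseudo cusp forms correspond to the nonzero elements of the kernel of
\[
B(\theta,\mu):H\oplus\IC\to H'\oplus\IC,\qquad
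(u,p)\mapsto\big(v\mapsto a(u,v)-p\,v_{*,0},\ \ u_{\infty,0}\big).
\]
For real $\theta$ the form $a$ is a compact perturbation of a coercive one, so $B$ is Fredholm of index zero. By Lemmas~\ref{diffeo} and~\ref{DtN}, $B$ is holomorphic in $\theta$ near $\theta_0$ if $\theta_0>0$, and it is admissible if $\theta_0=0$.

Let $\mu_0$ be real and $d=\dim\ker B(\theta_0,\mu_0)$. Choose real complements to the kernel and the range, and eliminate the invertible block. For $(\theta,\mu)$ near $(\theta_0,\mu_0)$ this gives a $d\times d$ matrix $M(\theta,\mu)$ and an injective map $U(\theta,\mu):\IC^d\to H\oplus\IC$ with
\begin{equation}\label{reduction}
\ker B=U(\ker M).
\end{equation}
Like $B$, both are holomorphic or admissible, and both are real for real arguments. We have $M(\theta_0,\mu_0)=0$, and $\partial_\mu M(\theta_0,\mu_0)$ is the map from the kernel to the cokernel induced by $\partial_\mu B$.

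\begin{lemma}\label{limit}
Let $\theta_0=0$ and $0\le\mu_0\le\Lambda$. Then $d>0$ if and only if $\mu_0=\frac14+\tau^2$ with $\tau\in\Sigma$. The order $e$ of the zero of $\det M(0,\mu)$ at $\mu_0$ is finite. Furthermore:
\begin{enumerate}
\item If $\tau$ is none of the $\tau_k$, then $e=d=m(\tau)$.
\item If $\tau=\tau_k$ and $m(\tau)=0$, then $e=d=1$, and the kernel is spanned by a pseudo cusp form with $u_*=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(u,p)$ lie in the kernel. If $\mu_0=0$, testing with $v=1$ gives $p=0$. Testing with $v=\bar u$ then shows that $u$ is constant, and so $u=0$. If $\mu_0>0$, then \eqref{green} applied to $F_1$ and $F_2$ gives $[u_*,\tilde c]=[u_*,c]=0$.

If \eqref{wronski} is nonzero, it follows that $u_*=0$, and the kernel consists of the even cusp forms. At $t=\tau_k$ it follows that $u_*$ is a multiple of $c$. The kernel is then spanned by the even cusp forms together with $F_2-\omega F_1$, whose constant terms are $(0,c/2)$. In view of Lemma~\ref{21} this proves the first assertion. Since $\Sigma$ is discrete, $e$ is finite.

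In case (1), evaluation at a cusp form annihilates the range of $B$. By counting dimensions, these functionals form the dual of the cokernel. We have $\partial_\mu N_n(0,\mu)=-f_n(Y)^{-2}\int_Y^\infty V_0f_n^2\,d\eta$. Hence $\partial_\mu a(u,v)=-\int_{\cT_0}uv\,dA$ for cusp forms $u,v$. This form is nondegenerate, so $\partial_\mu M$ is invertible and $e=d$.

In case (2), keep $\omega$ fixed and let $\mu$ vary in the solution $F_2-\omega F_1$. Apply $B$ to it and differentiate at $\mu_0$. We see that $\partial_\mu M=0$ would give a solution $v$ at $\mu_0$ with the same Cauchy data $(v_\infty(Y),v_\infty'(Y))$ as $\partial_\mu(\tilde c-\omega c)$. Then $[c,v_\infty]=\partial_\mu[c,\tilde c]\neq0$. But $F_1-\omega F_2$ has the constant terms $(c/2,0)$, so this contradicts \eqref{green}.
\end{proof}

\subsection{Thin triangles}

We will need to know that the eigenvalue of a pseudo cusp form cannot stay fixed as $\theta$ varies.

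\begin{lemma}\label{thin}
For fixed $\mu>0$, the set of $\theta\in(0,\pi/2)$ for which $\cT_\theta$ has a pseudo cusp form with eigenvalue $\mu$ is discrete.
\end{lemma}

\begin{proof}
By \eqref{reduction} this set is locally the zero set of an analytic function. So it is either discrete or the whole interval. It suffices to show that it omits all $\theta$ for which the width $w=\cos\theta$ is small.

Let $w\le\frac12$ and let $u$ be a real pseudo cusp form. After a change of sign, either $u$ has finite energy or $u$ tends to $-\infty$ at $e^{i\theta}$. In both cases $v=\max(u,0)$ has finite energy and
\[
\int|\nabla v|^2\,dx\,dy=\mu\int v^2y^{-2}\,dx\,dy\le\tfrac43\,\mu\int v^2\,dx\,dy ,
\]
where the gradient is Euclidean.

The function $u$ is real analytic and has mean zero on each horizontal segment with $y>1$. So $v\ne0$, and $v$ has a zero on each such segment. Hence $\int_{y>1}v^2\le w^2\int|\nabla v|^2$. The rest of the triangle lies in the strip $1-w\le y\le1$. Integration along vertical lines gives
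\[
\int_{y<1}v^2\le2\int_{1<y<1+w}v^2+4w^2\int|\nabla v|^2 .
\]
Altogether $\int v^2\le7w^2\int|\nabla v|^2$, and therefore $\mu\ge1/(10w^2)$.
\end{proof}

\section{The even cusp forms for large real $q$}\label{real}

From now on $\theta_0=0$. Let $\tau\in\Sigma$ and $\mu_0=\frac14+\tau^2\le\Lambda$. For small $\theta$ the function $\det M(\theta,\mu)$ has $e$ zeros in a small disc around $\mu_0$. Their power sums are contour integrals of $\mu^j\,\partial_\mu\det M/\det M$, so they belong to $\cA$. The zeros are therefore the roots of a polynomial to which Lemma~\ref{roots} applies. We call those of its distinct roots which are real for $\theta>0$ the \emph{real branches} at $\tau$. Let $\nu(\tau)$ be their number.

\begin{proposition}\label{phase}
Let $\mu=\frac14+t(q)^2$ be a real branch at $\tau$. For all large $q$ its pseudo cusp form is unique up to a factor. There is a real function $\beta$ such that this form is an even cusp form if and only if
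\begin{equation}\label{quant}
\Theta(q):=t(q)\log q+\beta(q)\in\pi\IZ .
\end{equation}
For some $\kappa>0$ there are asymptotic expansions
\begin{equation}\label{expansions}
t(q)\sim\tau+\sum_{j\ge1}t_jq^{-j\kappa},\qquad\beta(q)\sim\sum_{j\ge0}\beta_jq^{-j\kappa},
\end{equation}
which may be differentiated termwise, and not all $t_j$ vanish.
\end{proposition}

\begin{proof}
Let $b(\theta,\mu):\IC^d\to\IC^2$ be $U$ followed by $(u,p)\mapsto(u_{*,0},p)$. There is a pseudo cusp form with $u_*=0$ if and only if all $d\times d$ minors of the matrix $\binom Mb$ vanish. By Lemma~\ref{roots}(2), along our branch this happens either for all small $\theta>0$ or for none. Such a form is a nonconstant Neumann eigenfunction, so Theorem~\ref{HJ} excludes the first alternative.

Hence, for small $\theta>0$, a pseudo cusp form on the branch is determined by $u_*$. By \eqref{green} any two of these constant terms are proportional. So $M$ has rank $d-1$ along the branch. By Lemma~\ref{roots}(2) again, a fixed column of the adjugate of $M$ spans $\ker M$ for all small $\theta$, and its image under $b$ has a nonzero Puiseux expansion. After division by a power of $\theta$ we obtain a real pseudo cusp form $u$ for which $(u_*(Y),u_*'(Y))$ has a Puiseux expansion with nonzero constant term.

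Equation \eqref{mode} with $n=0$ has the solutions $\psi_s$ and $\psi_{1-s}$, where
\[
\psi_s(\eta)=\Big(\frac{\tanh\theta\eta}{\theta}\Big)^{s}\,{}_2F_1\Big(\frac s2,\frac{s+1}2;s+\frac12;\tanh^2\theta\eta\Big).
\]
Near $\eta=Y$ these are holomorphic in $(\theta^2,t)$, and for $\theta=0$ they are $\eta^s$ and $\eta^{1-s}$. Thus $u_*=A\psi_s+A^*\psi_{1-s}$, where $A$ and $A^*$ have Puiseux expansions with nonzero constant terms, and $A^*=\bar A$ for $\theta>0$. On the other hand, the connection formula for Legendre functions reads
\[
P_{s-1}(\coth\theta\eta)=2\re\Big(\gamma(t)\,(\theta/2)^s\,\psi_s(\eta)\Big),\qquad
\gamma(t)=\frac{\Gamma(-it)}{\sqrt\pi\,\Gamma(\frac12-it)} .
\]
So $u$ is a cusp form exactly when $A\,\gamma(t)^{-1}(\theta/2)^{-it}$ is real. This is \eqref{quant} with
\begin{equation}\label{beta}
\beta=t\log(2/\pi)+\arg A-\arg\gamma(t).
\end{equation}

Since $\arg A=\frac1{2i}\log(A/A^*)$, both $t$ and $\beta$ are holomorphic on a sector and have Puiseux expansions there. This gives \eqref{expansions}, and Cauchy's estimates justify differentiation. If all $t_j$ were zero, Lemma~\ref{roots}(2) with $g=\mu-\mu_0$ would show that the branch is constant. This is excluded by Lemma~\ref{thin}.
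\end{proof}

By \eqref{expansions} we have $q\,\Theta'(q)\to\tau>0$. So for each large integer $n$ the equation $\Theta(q)=\pi n$ has exactly one large solution $q_n$. We call $(q_n)$ the \emph{sequence of the branch}.

\begin{theorem}\label{structure}
For every $\Lambda$ there is a $q_0$ with the following property. Let $q\ge q_0$ be real and $\mu\le\Lambda$. Then $\cT_{\pi/q}$ has an even cusp form with eigenvalue $\mu$ if and only if
\[
(q,\mu)=\big(q_n,\tfrac14+t(q_n)^2\big)
\]
for some $n$ and for one of the finitely many real branches at the points $\tau\in\Sigma$ with $\frac14+\tau^2\le\Lambda$. For each branch there is a $C>0$ with
\[
q_n\sim Ce^{\pi n/\tau},\qquad t(q_n)\to\tau .
\]
If $\tau$ is none of the $\tau_k$, then $\nu(\tau)\le m(\tau)$, and $\nu(\tau)\ge1$ when $m(\tau)$ is odd.
\end{theorem}

\begin{proof}
Where $B(0,\mu_0)$ is invertible, so is $B(\theta,\mu)$ for nearby arguments. By Lemma~\ref{limit} and the compactness of $[0,\Lambda]$, every pseudo cusp form with $q$ large and $0\le\mu\le\Lambda$ lies on one of the stated branches. Proposition~\ref{phase} now gives the first two assertions, with $C=e^{-\beta_0/\tau}$. The last one follows from Lemma~\ref{limit}(1), because a real polynomial of odd degree has a real root.
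\end{proof}

\begin{theorem}\label{eisenstein}
Let $\tau=\pi/\log2$. There is a sequence $(q_n)$ satisfying \eqref{explicit} such that $\cT_{\pi/q_n}$ has an even cusp form with eigenvalue $\frac14+\tau^2+O(4^{-n})$. No other sufficiently large real $q$ carries an even cusp form with eigenvalue at most $21$. In particular the exceptional set in Theorem~\ref{HJ} is infinite.
\end{theorem}

\begin{proof}
We have $\frac14+\tau^2=20.79\ldots$. By Lemma~\ref{21}, $m(\tau)=0$, and $\tau$ is the only point of $\Sigma$ which matters for $\Lambda=21$. By Lemma~\ref{limit}(2) the polynomial at $\tau$ is linear. So there is exactly one branch, it is real, and it belongs to $\cA$. Hence \eqref{expansions} holds with $\kappa=2$.

In the limit $u_*$ is a real multiple of $c$, so we may take
\[
A(0)=\zeta^*(1+2i\tau)=\pi^{-1/2-i\tau}\,\Gamma(\tfrac12+i\tau)\,\zeta(1+2i\tau).
\]
Since $\tau\log2=\pi$, formula \eqref{beta} gives
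\[
\beta_0\equiv-2\tau\log\pi+\arg\big(\Gamma(i\tau)\,\zeta(1+2i\tau)\big)\pmod\pi .
\]
Finally $\tau\log q_n+\beta_0=\pi n+O(q_n^{-2}\log q_n)$, which is \eqref{explicit}. A different choice of the argument only shifts the index $n$.
\end{proof}

\begin{remark}
The same proof gives exactly one sequence $q_n\sim C_k2^{n/k}$ at $\tau_k$ for every $k$ with $m(\tau_k)=0$.
\end{remark}

\section{The even cusp forms for the Hecke triangle groups}\label{integer}

It remains to find out how often the sequence of a real branch takes integer values. Its leading term cannot decide this, as the example $2^n$ shows. We use the complete expansion, together with the fact that the eigenvalue moves.

\subsection{The expansion of $q_n$}

Fix a real branch. Put $\rho=e^{\pi/\tau}$ and $\rho_j=\rho^{1-j\kappa}$.

\begin{lemma}\label{infinite}
There are real polynomials $P_0,P_1,\dots$ such that, for every $J$,
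\[
q_n=\sum_{j=0}^JP_j(n)\,\rho_j^{\,n}+O\big(n^{J+1}\rho_{J+1}^{\,n}\big).
\]
Infinitely many of them are nonzero.
\end{lemma}

\begin{proof}
Put $X=C\rho^n$, $L=\log X$ and $\epsilon=X^{-\kappa}$, and write $q_n=Xe^v$. Then $v\to0$, and $\Theta(q_n)=\pi n$ becomes
\begin{equation}\label{implicit}
\tau v+\sum_{j\ge1}\big(t_j(L+v)+\beta_j\big)\,\epsilon^je^{-j\kappa v}\sim0 .
\end{equation}
Successive substitution expands $v$, and then $e^v$, in powers of $\epsilon$. The coefficient of $\epsilon^j$ is a polynomial in $L$ of degree at most $j$. As $L$ is linear in $n$, this proves the first assertion.

Let $l$ be the least index with $t_l\ne0$, and put $z=L\epsilon^l$. Then \eqref{implicit} determines $v$ as a formal power series in $z$ and $\epsilon$. Its part $v_0(z)$ of degree zero in $\epsilon$ satisfies $\tau v_0+t_l\,z\,e^{-l\kappa v_0}=0$. If only finitely many $P_j$ were nonzero, then $G(z)=e^{v_0(z)}$ would be a polynomial. The identity
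\[
G\big(-\tau t_l^{-1}\,v\,e^{l\kappa v}\big)=e^v
\]
would then hold between entire functions of $v$. Setting $v=0$ gives $G(0)=1$, whereas $v\to-\infty$ gives $G(0)=0$.
\end{proof}

\subsection{Integer values}

\begin{lemma}\label{grid}
There are an integer $r$ and an $\varepsilon>0$ with the following property. If $n$ is large, and
\[
0\le a_1<\dots<a_r\le\varepsilon n,\qquad0\le b_1<\dots<b_r\le\varepsilon n
\]
are integers, then the numbers $q_{n+a_i+b_k}$, $1\le i,k\le r$, are not all integers.
\end{lemma}

\begin{proof}
Let $d_j=1+\deg P_j$, with $d_j=0$ if $P_j=0$. Since $\rho_j\to0$, Lemma~\ref{infinite} allows us to choose $J$ with
\[
R:=\prod_{j\le J}\rho_j^{d_j}<1 .
\]
In particular $\rho_J<1$. Put $r=\sum_{j\le J}d_j$. We show that the determinant of $Z=(q_{n+a_i+b_k})_{i,k}$ satisfies $0<|\det Z|<1$. Below, $K>1$ denotes constants which depend only on the branch and on $J$.

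Let $V_a$ be the $r\times r$ matrix with entries $\binom{a_i}{h}\rho_j^{a_i}$. Its rows are indexed by $i$, and its columns by the pairs $(j,h)$ with $j\le J$ and $0\le h<d_j$. With $D$ the forward difference operator we have
\[
P_j(n+a+b)=\sum_{h,h'}\binom ah\binom b{h'}D^{h+h'}P_j(n).
\]
Hence
\[
Z=V_aG_nV_b^{\mathsf T}+Z',\qquad\|Z'\|=O(n^K\rho_{J+1}^{\,n}),
\]
where $G_n$ is block diagonal with the blocks $\rho_j^{\,n}\big(D^{h+h'}P_j(n)\big)_{0\le h,h'<d_j}$. The entries $D^{h+h'}P_j(n)$ vanish below the antidiagonal and equal a nonzero constant on it. Therefore $\det G_n$ is a nonzero constant times $R^n$, and $\|G_n^{-1}\|=O(n^K\rho_J^{-n})$.

Next, $\det V_a$ is a confluent generalized Vandermonde determinant. Up to a nonzero constant independent of $a$, it is the Schur polynomial
\[
\det(x_k^{a_i})\big/\det(x_k^{i-1}),
\]
evaluated at the point where each $\rho_j$ is repeated $d_j$ times. This polynomial is nonzero, has nonnegative integer coefficients, and has degree at most $ra_r$. As the $\rho_j$ are positive, $|\det V_a|\ge K^{-1-\varepsilon n}$. So the norms of $V_a$ and $V_a^{-1}$ are at most $K^{1+\varepsilon n}$, and the same holds for $V_b$.

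It follows that
\[
\big\|G_n^{-1}V_a^{-1}Z'(V_b^{\mathsf T})^{-1}\big\|=O\big(n^KK^{\varepsilon n}\rho^{-\kappa n}\big),
\]
which tends to zero if $\varepsilon$ is small. Then
\[
\det Z=(1+o(1))\det V_a\,\det V_b\,\det G_n .
\]
This is nonzero and $O(K^{\varepsilon n}R^n)$. For small $\varepsilon$ it tends to zero.
\end{proof}

We can now prove the bound \eqref{count}.

\begin{theorem}\label{main}
For every $\Lambda$ there is a $\delta>0$ such that the number of integers $q\le Q$ for which $G_q$ has an even Maa{\ss} cusp form with eigenvalue at most $\Lambda$ is $O\big((\log Q)^{1-\delta}\big)$. The implied constant depends on $\Lambda$.
\end{theorem}

\begin{proof}
By Theorem~\ref{structure} it suffices to consider one real branch. Put $I=\{n:q_n\in\IZ\}$. For large $n$ let $h=\lfloor\varepsilon n\rfloor$. Form the bipartite graph on two copies of $\{0,\dots,h\}$ in which $a$ is joined to $b$ when $n+a+b\in I$. By Lemma~\ref{grid} it contains no complete bipartite subgraph with $r$ vertices on each side. By the theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}, such a graph has $O(h^{2-1/r})$ edges.

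Each element of $I$ in $[n+h/2,\,n+h]$ gives at least $h/2$ edges. So this interval contains $O(n^{1-1/r})$ elements of $I$. A bounded number of such intervals cover $[N,2N]$. Summing over dyadic ranges, we find that $I$ has $O(N^{1-1/r})$ elements up to $N$. Finally, $q_n\le Q$ implies $n=O(\log Q)$.
\end{proof}

\begin{remark}
The determinant $\det(1-\mathcal K_s)$ has no zeros with $\re s>0$ \cite{MMS}. So, for fixed $T$ and all but $O((\log Q)^{1-\delta})$ of the integers $q\le Q$, every zero of $\det(1-\mathcal L_s)$ with $s=\frac12+it$ and $0<t\le T$ is due entirely to odd cusp forms.
\end{remark}

\begin{remark}
For $\Lambda=21$ the bound improves to $O(\log\log Q)$. Write $q_n=C2^n+\epsilon_n$ for the sequence of Theorem~\ref{eisenstein}. By Lemma~\ref{infinite}, $|\epsilon_n|$ is eventually positive and decreasing. If $q_n$ and $q_{n+a}$ are integers and $a\ge1$, then $\epsilon_{n+a}-2^a\epsilon_n$ is a nonzero integer. Since $\epsilon_n=O(n2^{-n})$, this forces $a\ge n-O(\log n)$.
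\end{remark}

Whether a sequence $(q_n)$ contains any integer at all remains open. For the sequence \eqref{explicit}, infinitely many integer terms would force $C2^n$ to lie within $O(n2^{-n})$ of an integer infinitely often. A mild Diophantine property of the single number $C$ would therefore exclude even cusp forms with eigenvalue at most $21$ for all large $G_q$. It would also be interesting to know whether the exceptional real $q$ become dense in $(2,\infty)$ when no bound is put on the eigenvalue.

\end{document}
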